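\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
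\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}[lem]{Proposition}

\title[Closed geodesics and entropy via kinetic Brownian motion]{Closed geodesics, topology and entropy via kinetic Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the generator of kinetic Brownian motion on an arbitrary closed Riemannian manifold. Its high frequency eigenvalues nearest to the real axis lie in parabolic bands. The first band obeys a Weyl law and a trace formula over closed geodesics. It determines the Euler characteristic of a surface and the length spectrum of a generic metric. When the noise tends to $0$, its mean position is given by Lyapunov exponents of the Jacobi equation at complex energy, and it determines the Kolmogorov--Sinai entropy of the geodesic flow. No assumption is made on the curvature.
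\end{abstract}

\maketitle

\section{Introduction}

Let $\Mm$ be a smooth, closed, connected Riemannian manifold of dimension $d=n+1\geq 2$. Kinetic Brownian motion describes a particle that travels on $\Mm$ at unit speed while its direction diffuses. It is governed by the operator
\[
P_\epsi=\frac1i\,(X+\epsi\Delta_\Ss),\qquad \epsi>0,
\]
on the unit tangent bundle $S\Mm$. Here $X$ generates the geodesic flow and $\Delta_\Ss\ge0$ is the Laplacian of the fibers. The $L^2$-spectrum $\Sigma(P_\epsi)$ is discrete, lies in $\{\Im\lambda\le0\}$, and is symmetric about the imaginary axis. We count eigenvalues with algebraic multiplicity.

Drouot \cite{Dr} proved that in negative curvature $\Sigma(P_\epsi)$ converges to the Pollicott--Ruelle resonances as $\epsi\to0$. He also predicted that $\Sigma(P_\epsi)$ is tied to closed geodesics and to topology when the curvature assumption is dropped \cite[\S1]{Dr}. In that generality there are no resonances to compare with. We confirm the prediction by showing that the noise produces, on every manifold, a structure which for resonances requires a pinched Anosov flow.

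\begin{theorem}\label{thm:1}
For every $K>0$ there is $C>0$ with the following property. If $\epsi>0$, $\lambda\in\Sigma(P_\epsi)$, $\mu=\Re\lambda\ge C(\epsi+\epsi^{-1})$ and $\Im\lambda\ge-K\sqrt{\epsi\mu}$, then for some integer $k\ge0$,
\[
\left|\frac{\Im\lambda}{\sqrt{\epsi\mu}}+\frac n2+k\right|\le C\left(\Big(\frac\epsi\mu\Big)^{1/4}+\frac1{\epsi\mu}\right).
\]
\end{theorem}

Fix a large $C$. The \emph{first band} is the set of eigenvalues with $\Re\lambda\ge C(\epsi+\epsi^{-1})$ and $\Im\lambda\ge-\frac{n+1}2\sqrt{\epsi\Re\lambda}$. We straighten it with the function
\begin{equation}\label{eq:F}
\begin{gathered}
F(z)=z+c_1z^{1/2}+c_2+c_3z^{-1/2},\\
c_1=-\frac{(1+i)n}2\epsi^{1/2},\quad c_2=\frac{in(3n-2)}{16}\epsi,\quad c_3=\frac{(1-i)n(2n^2-9n+6)}{256}\epsi^{3/2},
\end{gathered}
\end{equation}
which depends only on $d$ and $\epsi$. For fixed $\epsi$, discard finitely many eigenvalues and write the rest of the first band as $\lambda_j=F(z_j)$, with $z_j=\lambda_j+O(|\lambda_j|^{1/2})$.

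Let $\Delta\ge0$ be the Laplacian of $\Mm$, $\nu$ the Liouville probability measure on $S\Mm$, and $c_\Mm=(2\pi)^{-d}\vol(\Mm)\vol(\Ss^n)$. An oriented closed geodesic $\gamma$ has a length $|\gamma|$, a primitive length $|\gamma^\sharp|$, a Maslov index $m_\gamma$ and a linearized Poincar\'e map $\mathsf P_\gamma$. It is nondegenerate if $\Id-\mathsf P_\gamma$ is invertible, and we then set $a_\gamma=i^{-m_\gamma}|\gamma^\sharp|\,|\det(\Id-\mathsf P_\gamma)|^{-1/2}$. For $\varphi\in C_0^\infty(\R)$, let $\hat\varphi(z)=\int\varphi(t)e^{-itz}dt$.

\begin{theorem}\label{thm:2}
Fix any $\epsi>0$.
\begin{enumerate}
\item[$(i)$] The distance from $z_j$ to the spectrum of $\sqrt\Delta$ is $O(|z_j|^{-1/2})$, and
\[
\#\{j:\Re z_j\le r\}=d^{-1}c_\Mm r^d+O(r^{d-1}).
\]
\item[$(ii)$] There is a pseudodifferential operator $B$ of order $-1/2$ on $\Mm$ such that
\[
\sum_je^{-itz_j}-\Tr e^{-it(\sqrt\Delta+B)}\in C^\infty(\R).
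\]
The distribution $\sum_je^{-itz_j}$ is smooth away from $0$ and from the numbers $\pm|\gamma|$.
\item[$(iii)$] If $\varphi=1$ near $0$ and $\varphi$ has small support, then as $\mu\to+\infty$,
\[
\sum_j\hat\varphi(z_j-\mu)=2\pi c_\Mm\mu^{d-1}\left(1+\frac{(1-i)(2d-3)}{16\,\epsi^{1/2}\mu^{3/2}}\int_{S\Mm}\Ric(v,v)\,d\nu+O(\mu^{-7/4})\right).
\]
\item[$(iv)$] If $\varphi\in C_0^\infty((0,\infty))$ and the closed geodesics with length in $\operatorname{supp}\varphi$ are nondegenerate, then
\[
\sum_j\hat\varphi(z_j-\mu)=\sum_\gamma a_\gamma\,\varphi(|\gamma|)e^{i\mu|\gamma|}\left(1+\frac{1+i}{8\sqrt{\epsi\mu}}\int_\gamma\Ric(\dot\gamma,\dot\gamma)\right)+O(\mu^{-3/4}).
\]
\end{enumerate}
\end{theorem}

We next let $\epsi\to0$ at frequencies of size $1/\epsi$, where the first band stays at bounded distance from the real axis. Let $R=R(\cdot,v)v$ be the curvature operator on $v^\perp$. For $E\in\C$, consider the equation
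\begin{equation}\label{eq:jacobi}
J''+(R+E)J=0
\end{equation}
for complex normal fields along geodesics. Let $\Lambda(E)$ be the $\nu$-average of the sum of its $n$ largest Lyapunov exponents. By Pesin's formula \cite{Pe}, $\Lambda(0)$ is the Kolmogorov--Sinai entropy $h_\nu$ of the geodesic flow.

\begin{theorem}\label{thm:3}
There is $\sigma_0$ such that the following holds for every $\sigma\ge\sigma_0$. Let $\Sigma_{\epsi,r}$ be the part of the first band where $|\Re\lambda-\sigma/\epsi|\le r$. When $\epsi\to0$ and then $r\to\infty$,
\[
\#\Sigma_{\epsi,r}=(1+o(1))\,2r\,c_\Mm\Big(\frac\sigma\epsi\Big)^{d-1},\qquad
\frac1{\#\Sigma_{\epsi,r}}\sum_{\lambda\in\Sigma_{\epsi,r}}\Im\lambda=-\frac{\Lambda(2i\sigma)}2+o(1).
\]
If the geodesic flow is ergodic, then also
\[
\frac1{\#\Sigma_{\epsi,r}}\sum_{\lambda\in\Sigma_{\epsi,r}}\Big|\Im\lambda+\frac{\Lambda(2i\sigma)}2\Big|=o(1).
\]
In all cases, $\sigma\mapsto\Lambda(2i\sigma)$ is real analytic on $(0,\infty)$ and tends to $h_\nu$ as $\sigma\to0$.
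\end{theorem}

Here $o(1)$ stands for a quantity $q$ with $\lim_{r\to\infty}\limsup_{\epsi\to0}|q|=0$.

\begin{corollary}\label{cor}
$(i)$ A single spectrum $\Sigma(P_\epsi)$ determines the dimension, the volume and the total scalar curvature of $\Mm$, hence its Euler characteristic if $d=2$. If the unoriented closed geodesics are nondegenerate and have distinct lengths, it also determines the numbers $|\gamma|$, $|\det(\Id-\mathsf P_\gamma)|$ and $\int_\gamma\Ric(\dot\gamma,\dot\gamma)$.

$(ii)$ The spectra $\Sigma(P_\epsi)$ along any sequence $\epsi\to0$ determine $h_\nu$. They also determine whether $\Mm$ has constant curvature, and they characterize the round sphere in every dimension.
\end{corollary}

These results concern frequencies $|\Re\lambda|\ge C/\epsi$. We locate the higher bands but do not count their eigenvalues. Drouot's other question, on the accumulation points of $\Sigma(P_\epsi)$ in bounded sets when the flow is not Anosov, is not addressed here.

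\subsection*{Motivation and outline of proof}
The operator $P_\epsi$ is a scalar relative of Bismut's hypoelliptic Laplacian \cite{Bi}, and its spectrum has mostly been studied at the two ends of the range of $\epsi$. The limit $\epsi\to0$ in \cite{Dr} follows work of Dyatlov--Zworski \cite{DZ} on elliptic noise. For $\epsi\to\infty$, Kolb--Weich--Wolf \cite{KWW} treated surfaces of constant curvature, and Ren--Tao \cite{RT} proved on all closed manifolds that the rescaled spectrum converges to that of $\Delta$. These theorems describe finitely many eigenvalues at a time. On flat tori, $P_\epsi$ separates into Mathieu-type operators with imaginary potential. Their eigenvalue branches of size $\sqrt\epsi$ are well known, see for instance \cite{GS,DPSV}, and $F$ is the classical expansion of the first one. We are not aware of an earlier band structure or trace formula for $P_\epsi$ in variable curvature.

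The closest results to ours are those of Faure--Tsujii \cite{FT1,FT2}. They proved that the resonances of a contact Anosov flow lie in bands. Under a pinching condition the first band is isolated, obeys a Weyl law and concentrates on a line. That line is $\Im\lambda=-h_\nu/2$, the value at $\sigma=0$ of the curve in Theorem~\ref{thm:3}. In our setting hyperbolicity comes from the noise. At frequency $\mu$, it shifts the Jacobi equation to the energy $E=2i\epsi\mu$, and \eqref{eq:jacobi} is uniformly hyperbolic for every metric when $E\notin\R$.

In \S\ref{sec:3} we use the unstable bundle of \eqref{eq:jacobi} to build operators that lower the band index. They play the role of the horocyclic operators of Dyatlov--Faure--Guillarmou \cite{DFG} and Ceki\'c--Guillarmou \cite{CG}. The errors are controlled by a commutator estimate in the tradition of H\"ormander and Kohn \cite[\S22.2]{Ho}, which is uniform in $\epsi$ and $\mu$.

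In \S\ref{sec:4} we show that a function almost killed by the lowering operators is determined by its integral over the fibers, and that this integral almost solves a Helmholtz equation. Such a pushforward appears for hyperbolic manifolds in \cite{DFG}, and for large $\epsi$ in \cite{RT}. We obtain a Grushin problem for the first band, as Sj\"ostrand--Zworski \cite{SZ1} did for the bands of resonances of convex obstacles.

In \S\ref{sec:5} we fix $\epsi$ and compute the effective Hamiltonian to all orders, with symbols of Hermite type \cite{Bo} in a covariant calculus \cite{Wi}. This reduces Theorem~\ref{thm:2} to the formula of Chazarain \cite{Ch} and Duistermaat--Guillemin \cite{DG}. In \S\ref{sec:6} we fix $\epsi\mu$. The effective Hamiltonian is then a damped half-wave operator, and we adapt Sj\"ostrand's method \cite{Sj2} for damped waves.

\section{Preliminaries}

\subsection{Operators on the frame bundle}\label{sec:2.1}
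As in \cite{Dr}, we compute on the bundle $O\Mm$ of orthonormal frames $(e_0,\dots,e_n)$. It fibers over $S\Mm$ through $v=e_0$, with group $O(n)$. Indices $a,b$ run from $0$ to $n$, and $j,j'$ from $1$ to $n$. Let $H_a$ be the horizontal lift of $e_a$, so that $H_0=X$. Let $V_{ab}$ generate the rotation of $e_a$ towards $e_b$, and put $V_j=V_{0j}$. All these fields are divergence free.

The operator $-\sum_{a<b}V_{ab}^2$ commutes with each $V_{ab}$ and equals $\Delta_\Ss$ on functions on $S\Mm$. We use it to extend $P_\epsi$ to $O\Mm$. The operator $-\sum H_a^2$ commutes with $O(d)$ and equals $\Delta$ on functions on $\Mm$. With $V=(V_j)$ and $H=(H_j)$, the structure equations give
\begin{equation}\label{eq:structure}
[V_j,X]=H_j,\qquad [V_j,H_j]=-X,\qquad [X,H]=RV+\text{a combination of the }V_{jj'}.
\end{equation}
Moreover $[V_j,H_{j'}]=0$ for $j\ne j'$, the fields $V_{jj'}$ commute with $X$ and rotate $H$ and $V$, and the brackets $[H_a,H_b]$ are vertical.

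H\"ormander's condition holds. Hence $P_\epsi$ is hypoelliptic and has compact resolvent on $L^2(S\Mm)$, see \cite[\S2]{Dr} or \cite[\S2.2]{RT}.

A \emph{tensor} of rank $p$ is a smooth $O(n)$-equivariant map $U:O\Mm\to(\C^n)^{\otimes p}$. Tensors of rank $0$ are functions on $S\Mm$. If $U$ has rank $p$, then $VU$ and $HU$ have rank $p+1$, and $|V_{jj'}U|\le C_p|U|$.

\subsection{Rescaling}\label{sec:2.2}
Given a frequency $\mu>0$, set
\[
\sigma=\epsi\mu,\qquad\delta=(\epsi/\mu)^{1/4},\qquad\text{so that}\quad\mu\delta^2=\epsi\delta^{-2}=\sqrt\sigma.
\]
\emph{We always assume $\delta\le1\le\sigma$, and constants do not depend on $\delta,\sigma$ unless we say so.} Define
\[
\VV_{ab}=\delta V_{ab},\qquad\VV_j=\VV_{0j},\qquad\HH_j=\frac{H_j}{\mu\delta},\qquad\YY=\frac{X-i\mu}{\sqrt\sigma},\qquad\XX=\delta\YY.
\]
These operators are skew-adjoint, and
\begin{equation}\label{eq:PP}
\frac i{\sqrt\sigma}(P_\epsi-\lambda)=\PP-w,\qquad\PP=\YY-\sum_{a<b}\VV_{ab}^2,\qquad\lambda=\mu-i\sqrt\sigma\,w.
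\end{equation}
We call $\VV_{ab},\HH_j,\XX$ \emph{letters} and write $Z^I$ for a product of $|I|$ letters. Let $\|\cdot\|$ be the $L^2$-norm and $\|u\|_k^2=\sum_{|I|\le k}\|Z^Iu\|^2$. The symbol $\DD^k$ denotes any operator $\sum_{|I|\le k}c_IZ^I$ whose coefficients are bounded in $C^\infty(O\Mm)$. By \eqref{eq:structure},
\begin{equation}\label{eq:comm}
[\VV_j,\YY]=\HH_j,\qquad[\VV_j,\HH_j]=-i-\delta\XX,\qquad[\YY,\HH]=\sigma^{-1}R\VV+\sigma^{-1}\textstyle\sum\DD^0\VV_{jj'}.
\end{equation}
Every other bracket of two letters is $\delta\DD^1$, and $\YY$ commutes with $\XX$ and $\VV_{jj'}$. The bracket of a letter with a fixed smooth function $c$ is $\delta\DD^0$. In particular,
\begin{equation}\label{eq:mult}
\|cu\|_k\le\big(C_k\sup|c|+O_c(\delta)\big)\|u\|_k.
\end{equation}

Throughout, $\theta\in C_0^\infty((-2,2);[0,1])$ equals $1$ on $[-1,1]$.

\subsection{Wave traces}\label{sec:2.3}
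Let $\Psi^p$ be the pseudodifferential operators on $\Mm$ of order $p$ and type $(1,0)$. Let $D$ be $\sqrt\Delta$ plus the orthogonal projection on constants, so that $D>0$. We identify $T\Mm$ with $T^*\Mm$. For $c\in C^\infty(S\Mm)$, $\Op(c)\in\Psi^0$ is a classical operator with principal symbol $c(x,\xi/|\xi|)$. Its essential norm is $\sup|c|$, and the local Weyl law \cite[\S29.1]{Ho} reads
\begin{equation}\label{eq:weyl}
\Tr\big(\Op(c)1_{[0,r]}(D)\big)=d^{-1}c_\Mm r^d\int c\,d\nu+O(r^{d-1}).
\end{equation}

For a smooth family $C(t)\in\Psi^p$, let $I(\mu)=\Tr\int\varphi(t)e^{it(\mu-D)}C(t)\,dt$. Call $0$ and the numbers $\pm|\gamma|$ periods. We use the following facts as $\mu\to+\infty$, from \cite{Ch}, \cite{DG} and \cite[\S29.1]{Ho}. The factor $C(t)$ only changes the amplitude of the Fourier integral operator $e^{-itD}$.
\begin{enumerate}
\item[(W1)] If $\operatorname{supp}\varphi$ contains no period, then $I(\mu)=O(\mu^{-\infty})$.
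\item[(W2)] If the only period in $\operatorname{supp}\varphi$ is $0$, then $I$ is a symbol of order $d-1+p$. Suppose that $\varphi=1$ near $0$ and that $C$ is a fixed classical operator with principal symbol $c$. Then $I=2\pi c_\Mm\mu^{d-1+p}\int c\,d\nu$ modulo a symbol of order $d-2+p$. For $C=\Id$ the remainder is $O(\mu^{d-3})$.
\item[(W3)] For $\varphi$ as in Theorem~\ref{thm:2}$(iv)$, $I=O(\mu^p)$. If $C(t)$ is classical, then $I=\mu^p\sum_\gamma a_\gamma c_\gamma\varphi(|\gamma|)e^{i\mu|\gamma|}+O(\mu^{p-1})$, where $c_\gamma$ is the mean over $\gamma$ of the principal symbol of $C(|\gamma|)$.
\end{enumerate}

\section{Band structure}\label{sec:3}

\subsection{A uniform hypoelliptic estimate}

\begin{lem}\label{lem:hypo}
For all $K,k$ there is $C$ such that if $|\Re w|\le K$ and $|\Im w|\le\delta^{-1}$, then
\[
u\in C^\infty(O\Mm)\ \Rightarrow\ \|u\|_k\le C\|(\PP-w)u\|_k+C\|u\|.
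\]
\end{lem}

\begin{proof}
Let $f=(\PP-w)u$ and $N_k=\|f\|_k+\|u\|_k$. We have the energy identity
\begin{equation}\label{eq:energy}
\Re\lr{(\PP-w)U,U}=\sum_{a<b}\|\VV_{ab}U\|^2-\Re w\,\|U\|^2.
\end{equation}
For $|I|\le k$, \eqref{eq:comm} gives $[\PP,Z^I]=\DD^k+\sum\VV_{ab}\DD^k$. Apply \eqref{eq:energy} to $Z^Iu$, integrate the last term by parts and absorb it. This bounds the first term below, and the second follows from the same commutator formula:
\begin{equation}\label{eq:gain}
\|\VV_{ab}Z^Iu\|+\|(\PP-w)Z^Iu\|\le CN_k,\qquad|I|\le k.
\end{equation}

Now let $U=Z^Iu$ with $|I|\le k-1$, and $\YY'=\YY-i\Im w$. Since $\YY'$ is skew-adjoint,
\[
\Big\|\Big(\YY'-\sum\VV_{ab}^2\Big)U\Big\|^2=\|\YY'U\|^2+\Big\|\sum\VV_{ab}^2U\Big\|^2+2\sum_j\Re\lr{\HH_jU,\VV_jU}.
\]
By \eqref{eq:gain} at level $k-1$, we get $\|\YY'U\|^2\le CN_{k-1}N_k$. Next, $\HH_j=[\VV_j,\YY']$ gives
\[
\|\HH_jU\|^2=-\lr{\YY'U,\VV_j\HH_jU}-\lr{\HH_j\VV_jU,\YY'U}+\lr{\VV_jU,[\YY,\HH_j]U}.
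\]
By \eqref{eq:gain} at level $k$, this is at most $CN_{k-1}^{1/2}N_k^{3/2}$. Finally $\|\XX U\|\le\|\YY'U\|+\|U\|$ and $\|\VV_{ab}U\|\le CN_{k-1}$. Thus $\|u\|_k\le CN_{k-1}^{1/4}N_k^{3/4}$. Young's inequality gives $N_k\le C(\|f\|_k+N_{k-1})$, and we conclude by induction.
\end{proof}

\subsection{Lowering operators}
For a symmetric tensor $m$ of rank $2$, let $\fa_m=\HH+m\VV$. By \eqref{eq:comm},
\begin{gather*}
[\PP,\VV]=-\HH,\qquad[\PP,m]=\sigma^{-1/2}Xm+\delta\DD^1,\\
[\PP,\HH]=(2i+\sigma^{-1}R)\VV+\sigma^{-1}\textstyle\sum\DD^0\VV_{jj'}+\delta\DD^2.
\end{gather*}
Hence, on functions on $S\Mm$ and with remainder bounds that depend on $m$,
\begin{equation}\label{eq:ladderm}
(\PP+m)\fa_m=\fa_m\PP+r_m\VV+\delta\DD^2,\qquad r_m=\sigma^{-1/2}Xm+m^2+2i+\sigma^{-1}R.
\end{equation}
Let $m_0=1-i$, so that $m_0^2+2i=0$, and write $\fa=\fa_{m_0}$. Then on all of $C^\infty(O\Mm)$,
\begin{equation}\label{eq:ladder}
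(\PP+m_0)\fa=\fa\PP+\eta\DD^2,\qquad\eta=\delta+\sigma^{-1}.
\end{equation}

\begin{proposition}\label{prop:res}
For all $K,p$ there are $C,k_0$ with the following property. Let $|\Re w|\le K$, $|\Im w|\le\delta^{-1}$ and $\rho=\dist(\Re w,\frac n2+\mathbb Z_{\ge0})\ge C\eta$. Then for every tensor $U$ of rank $p$ and every $k\ge k_0$,
\[
\|U\|_k\le C_k\,\rho^{-1}\|(\PP-w)U\|_k.
\]
\end{proposition}

\begin{proof}
Fix an integer $J\ge K+1$. Let $k_0=J+1$ and $e=\|(\PP-w)U\|_{k_0}+\eta\|U\|_{k_0}$. For $l\le J$, consider the tensor $U_l=\fa^lU$ of rank $p+l$. By \eqref{eq:ladder}, $\|(\PP-w+lm_0)U_l\|\le Ce$. Since $|\VV_{jj'}U_l|\le C\delta|U_l|$, the identity \eqref{eq:energy} gives
\begin{equation}\label{eq:e1}
\big|\,\|\VV U_l\|^2-(\Re w-l)\|U_l\|^2\big|\le Ce\|U_l\|.
\end{equation}
In particular $\|U_J\|\le Ce$ and $\|\VV U_l\|\le C(\|U_l\|+e)$.

We compute $\|\VV U_l\|$ in a second way. The middle relation in \eqref{eq:comm} gives
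\[
2\Im\lr{\HH U_l,\VV U_l}=n\|U_l\|^2+O(e\|U_l\|).
\]
Substituting $\HH U_l=U_{l+1}-m_0\VV U_l$ and using $\Im m_0=-1$, we get for $l<J$
\begin{equation}\label{eq:e2}
\Big|\,\|\VV U_l\|^2-\frac n2\|U_l\|^2\Big|\le\|U_{l+1}\|\,\|\VV U_l\|+Ce\|U_l\|.
\end{equation}
Let $\rho_l=|\Re w-l-n/2|$. By \eqref{eq:e1} and \eqref{eq:e2}, $\rho_l\|U_l\|^2\le C(\|U_{l+1}\|+e)(\|U_l\|+e)$. Whether or not $\|U_l\|\le e$, this implies
\[
\rho_l\|U_l\|\le C(\|U_{l+1}\|+e).
\]
At most one $\rho_l$ is smaller than $1/2$. Descending from $l=J$, we obtain $\|U\|\le Ce/\rho$. Lemma~\ref{lem:hypo} then gives $\|U\|_{k_0}\le Ce/\rho$, and we absorb $\eta\rho^{-1}\|U\|_{k_0}$. Another use of Lemma~\ref{lem:hypo} covers $k>k_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Take $\mu=\Re\lambda$, so that $w=-\Im\lambda/\sqrt\sigma\in[0,K]$. Eigenfunctions are smooth, so Proposition~\ref{prop:res} with $p=0$ forces $\rho<C\eta$.
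\end{proof}

\section{Reduction to the base}\label{sec:4}

In this section $\delta$ is small, and $o(1)$ refers to any family of parameters with $\delta\to0$ and $\sigma\ge1$. Note that $\mu\to\infty$ along such a family. We fix a large number $L$ and set
\[
\ell=L\sqrt\sigma,\qquad\Pi=1_{[\mu-\ell,\mu+\ell]}(D),\qquad\Pi^\perp=\Id-\Pi,\qquad\WW=\Pi L^2(\Mm).
\]

\subsection{Integration over the fibers}
Define
\[
Su(x)=\delta^{-n/2}\int_{S_x\Mm}u(x,v)\,dv.
\]
We extend $S$ to functions on $O\Mm$ by first averaging over $O(n)$. Then $S\VV_{ab}=0$. Given a symmetric tensor $m$, an \emph{$m$-lift} is a family of linear maps $T:\WW\to C^\infty(S\Mm)$ such that for all $k$,
\begin{equation}\label{eq:lift}
\|Tg\|_k\le C_k\|g\|,\qquad\|\fa_mTg\|_k+\|STg-g\|=o(1)\|g\|.
\end{equation}

\begin{lem}\label{lem:static}
$(a)$ For $u\in C^\infty(O\Mm)$, $\|Su\|\le C\|u\|_d$.

$(b)$ For $u\in C^\infty(S\Mm)$, $\|u\|\le C\big(\|Su\|+\|\fa u\|_d+\|\XX u\|+\delta^{1/4}\|u\|_{d+1}\big)$.

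$(c)$ If $\sup|m-m_0|\le1/4$, there is an $m$-lift whose constants $C_k$ do not depend on $m$ or $L$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We first prove $(a)$ and $(b)$ on Euclidean $\R^d$. After a Fourier transform in $x$, the letters $\XX,\HH_j$ multiply by the components of $i(\xi-\mu v)/(\mu\delta)$ in the frame. Since
\[
\int_{\Ss^n}\Big(1+\frac{|\xi-\mu v|}{\mu\delta}\Big)^{-2d}dv\le C\delta^n,
\]
$(a)$ follows from the Cauchy--Schwarz inequality and Plancherel's theorem.

We prove $(b)$ for each fixed $\xi$. Let $\AAA=\{||\xi|-\mu|\le\mu\delta\}$. If $\xi\notin\AAA$, then at every $v$ we have $|\XX|\ge1/2$ or $|\HH|\ge\delta^{-1/4}$, which gives $(b)$. If $\xi\in\AAA$, put $\omega=\xi/|\xi|$ and parametrize the hemisphere around $\omega$ by
\begin{equation}\label{eq:y}
v=\delta y+(1-\delta^2|y|^2)^{1/2}\omega,\qquad y\in\omega^\perp.
\end{equation}
Off the cap $|y|\le\delta^{-1/4}$ we have $|\xi-\mu v|\ge c\mu\delta^{3/4}$. So we may multiply $u$ by $\theta(\delta^{1/4}|y|)$, at a cost $O(\delta^{1/4})\|u\|_{d+1}$. On the support of this cutoff, use the frame obtained by rotating $\omega$ to $v$ in their common plane. Then
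\[
\HH_j=-i(1+O(\delta))y_j,\qquad dv=\delta^n(1+O(\delta))dy,
\]
and $\VV_j-\p_{y_j}$, acting on tensors, has coefficients that are $O(\delta)$ with all their derivatives. It therefore suffices to prove
\begin{equation}\label{eq:model}
\|\phi\|_{L^2(\R^n)}\le C\Big|\int\phi\,dy\Big|+C\|(m_0\p_y-iy)\phi\|_{\mathcal B^d},
\end{equation}
where $\|\phi\|_{\mathcal B^d}=\sum_{|\alpha|+|\beta|\le d}\|y^\alpha\p^\beta\phi\|$. Up to the factor $m_0$ and conjugation by $e^{i|y|^2/4}$, the operators $m_0\p_{y_j}-iy_j$ are the annihilation operators $\p_{y_j}+y_j/2$. Their joint kernel is spanned by
\begin{equation}\label{eq:psi}
\psi(y)=e^{-(1-i)|y|^2/4}.
\end{equation}
Expanding in Hermite functions, we see that the last term of \eqref{eq:model} controls $\|\phi-c\psi\|_{\mathcal B^d}$ for some $c\in\C$. The integral is continuous on $\mathcal B^d$ and $\int\psi\ne0$. This proves \eqref{eq:model}.

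\textbf{Step 2.} We freeze coefficients at the scale $r=\delta^{3/4}$. Take a partition $\sum\chi_\alpha^2=1$ on $\Mm$ with bounded overlap, where $\chi_\alpha$ is supported in a ball $B(x_\alpha,r)$ and $|\nabla^k\chi_\alpha|\le C_kr^{-k}$. The bracket of a letter with $\chi_\alpha$ is $O((\mu\delta r)^{-1})=O(\delta^{1/4})$, and iterated brackets are smaller.

In each ball, use normal coordinates and radially parallel frames. The operators $S$ and $V_{ab}$ then coincide with the Euclidean ones. The field $H_a$ differs from the Euclidean one by horizontal fields with coefficients $O(|x|^2)$ and vertical fields with coefficients $O(|x|)$. Since $H_0/(\mu\delta)=i/\delta+\XX$, each letter differs from the Euclidean one by an operator of degree one in the letters, with coefficients $O(r^2/\delta+r)=O(\delta^{1/2})$. The same bound holds for the iterated brackets of these coefficients with letters. Now apply Step 1 to $\chi_\alpha u$ and sum the squares. This proves $(a)$ and $(b)$.

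\textbf{Step 3.} In the chart at $x_\alpha$, let $T_\alpha$ be the Fourier multiplier with values in functions of $v$ given by
\[
c_\alpha(\omega)\,\delta^{-n/2}\,1_\AAA(\xi)\,\theta(\delta^{1/4}|y|)\exp\Big(\frac i2\,m(x_\alpha,\omega)^{-1}y\cdot y\Big).
\]
The Gaussian decays uniformly and is annihilated by $m(x_\alpha,\omega)\p_y-iy$. We choose the bounded factor $c_\alpha(\omega)$ so that $ST_\alpha$ is the multiplier $1_\AAA$. Let $T=\sum\chi_\alpha T_\alpha\chi_\alpha$. On the supports, $m(x,v)-m(x_\alpha,\omega)=O(\delta^{3/4})$. Steps 1 and 2 thus give the bounds on $Tg$ and $\fa_mTg$.

Finally, $||\xi|^2-\mu^2|\ge\mu^2\delta$ off $\AAA$. For $g\in\WW$, comparing the Euclidean Laplacian of $\chi_\alpha g$ with $\chi_\alpha\Delta g$ yields
\[
\|STg-g\|\le C(\mu^2\delta)^{-1}\big(\mu\ell+\mu^2r^2+\mu r^{-1}\big)\|g\|\le C(L\delta+\delta^{1/4})\|g\|.\qedhere
\]
\end{proof}

\subsection{The equation on the base}
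Let $\Delta_\mu=(\Delta-\mu^2)/(2\mu\sqrt\sigma)$.

\begin{lem}\label{lem:moment}
$(a)$ For every symmetric tensor $m$ and $u\in C^\infty(S\Mm)$,
\begin{equation}\label{eq:moment}
\Delta_\mu Su=-iS\PP u+\frac i2S(\tr m\cdot u)-\frac12S\big(\HH\cdot\fa_m+\XX^2+\delta\DD^1\big)u.
\end{equation}

$(b)$ Let $c\in C^\infty(S\Mm)$. If a family $u\in C^\infty(S\Mm)$ is bounded in every norm $\|\cdot\|_k$, then $Su\to0$ weakly and $\|S(cu)-\Op(c)Su\|=o(1)$.
\end{lem}

\begin{proof}
We have $\Delta S=-S\sum H_a^2$. Insert $X=i\mu+\sqrt\sigma\YY$ and use $S\YY=S\PP$ to get
\[
\Delta_\mu S=-iS\PP-\tfrac12S(\HH\cdot\HH+\XX^2).
\]
Write $\HH\cdot\HH=\HH\cdot\fa_m-\HH\cdot m\VV$ and move $\VV$ to the left, where $S$ kills it. By \eqref{eq:comm}, $S\,\HH\cdot m\VV=iS\tr m+\delta S\DD^1$. This proves $(a)$.

The same computation shows $\|(\Delta-\mu^2)Su\|=O(\mu^2\delta)$. Hence $\|(D/\mu-1)Su\|\to0$, and $Su\to0$ weakly. The functions $c$ for which $(b)$ holds form an algebra, because $\Op(c)\Op(c')-\Op(cc')$ is compact. By \eqref{eq:mult} and Lemma~\ref{lem:static}$(a)$, this algebra is closed in $C^\infty(S\Mm)$ for the uniform norm. By the Stone--Weierstrass theorem it suffices to treat $c=\lr{Y(x),v}$, where $Y$ is a vector field on $\Mm$. The horizontal lift of $Y$ is $i\mu c+\mu\delta\DD^1$, and $S$ intertwines it with $Y$. Therefore
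\[
S(cu)=(i\mu)^{-1}YSu+o(1)=-iYD^{-1}Su+o(1),
\]
and $-iYD^{-1}$ has principal symbol $c$.
\end{proof}

\subsection{A Grushin problem}
Let $\Omega=\{|\Re w-n/2|<2/3,\ |\Im w|<L/2\}$. For an $m$-lift $T$ and $w\in\Omega$, consider the problem
\begin{equation}\label{eq:grushin}
(\PP-w)u+Tu_-=f\in L^2(S\Mm),\qquad\Pi Su=g\in\WW,
\end{equation}
with unknowns $u$ in the domain of $\PP$ and $u_-\in\WW$.

\begin{proposition}\label{prop:grushin}
There are $L_0,\eta_0>0$, depending only on $\Mm$ and on the constants $C_k$ in \eqref{eq:lift}, with the following property. If $L\ge L_0$, $\sup|m-m_0|+\sigma^{-1}\le\eta_0$ and $\delta$ is small enough, then \eqref{eq:grushin} has a unique solution. For every $k$ there is $k'$ such that, when $f$ is smooth,
\begin{equation}\label{eq:gbound}
\|u\|_k+\|u_-\|\le C'_k\big(\|f\|_{k'}+L\|g\|\big),
\end{equation}
with $C_k'$ independent of $m$ and $L$.
\end{proposition}

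\begin{proof}
The problem is Fredholm of index $0$, and $u$ is smooth when $f$ is. So it suffices to prove \eqref{eq:gbound}. Let $N=\|u\|+\|u_-\|$ and $e=\|f\|_{k'}+(\eta_0+o(1))N$ with $k'$ large. By Lemma~\ref{lem:hypo}, $\|u\|_k\le C(N+\|f\|_k)$, so we only have to bound $N$. The indices $k$ used below depend only on $d$.

Since $\XX=\delta(\PP+\sum\VV_{ab}^2)$, the equation gives $\|\XX u\|_k\le Ce$. By \eqref{eq:lift} and \eqref{eq:mult}, $\|\fa Tu_-\|_k\le Ce$. Hence \eqref{eq:ladder} gives $\|(\PP-w+m_0)\fa u\|_k\le Ce$. As $\Re(w-m_0)\le n/2-1/3$, Proposition~\ref{prop:res} yields $\|\fa u\|_k\le Ce$. Now \eqref{eq:moment}, applied with $m_0$, becomes
\[
\big\|\big(\Delta_\mu+iw-\tfrac i2nm_0\big)Su-iu_-\big\|\le Ce.
\]
The operator in parentheses commutes with $\Pi$. It is $O(L)$ on $\WW$, and it is bounded below by $L/4$ on $\WW^\perp$ if $L_0$ is large. Thus
\[
\|u_-\|\le CL\|g\|+Ce,\qquad\|\Pi^\perp Su\|\le Ce.
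\]
Lemma~\ref{lem:static}$(b)$ then gives $\|u\|\le C\|g\|+Ce$. If $\eta_0$ is small, we absorb the multiple of $N$ contained in $e$.
\end{proof}

Write $u_-=E_-(w)f+E_{-+}(w)g$. These operators are holomorphic in $w$, and $E_-T=\Id$ on $\WW$. By the Schur complement formula \cite[\S2]{SZ2}, \emph{the eigenvalues of $\PP$ on $L^2(S\Mm)$ that lie in $\Omega$ are the zeros of $\det E_{-+}$, with multiplicities.}

\section{The trace formula}\label{sec:5}

In this section $\epsi$ is fixed and constants may depend on it. As $\mu\to\infty$ we have $\delta\to0$ and $\sigma\to\infty$.

\subsection{Symbols concentrated near $v=\xi/|\xi|$}
For $\xi\in T_x\Mm\setminus0$, define $y\in\omega^\perp$ by \eqref{eq:y}, with $\delta$ replaced by $\delta_\xi=(\epsi/|\xi|)^{1/4}$. Let $\SSS^p$ consist of the functions
\[
a(x,v,\xi)=\theta(4|v-\omega|)\,\tilde a(x,\xi,y),
\]
where $\tilde a$ vanishes near $\xi=0$ and is a symbol of order $p$ and type $(1,0)$ in $(x,\xi)$, with values in the Schwartz functions of $y$. We work modulo symbols of order $-\infty$. Multiplication by smooth functions of $(x,v,\omega)$ preserves $\SSS^p$. So does the horizontal derivative $\nabla$, in which $v$ and $\xi$ are parallel transported. Derivatives in $v$ raise the order by $1/4$. The chain rule gives, for $a\in\SSS^p$,
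\begin{equation}\label{eq:rules}
\begin{gathered}
\p_\xi a=-(|\xi|\delta_\xi)^{-1}\p_ya\mod\SSS^{p-1},\qquad\text{so that }\p_\xi a\in\SSS^{p-3/4},\\
\big(\lr{v,\xi}-|\xi|-i\epsi\Delta_\Ss\big)a=-\sqrt{\epsi|\xi|}\,Qa\mod\SSS^p,\qquad Q=\tfrac12|y|^2-i\textstyle\sum\p_{y_j}^2.
\end{gathered}
\end{equation}

With $r_0$ less than half the injectivity radius, set
\[
T_af(x,v)=\frac1{(2\pi)^d}\int_{T_x\Mm}\int_{T_x\Mm}e^{-i\lr{\xi,\zeta}}a(x,v,\xi)\,\theta(|\zeta|/r_0)f(\exp_x\zeta)\,d\zeta d\xi.
\]
In a chart, $T_a$ is a pseudodifferential operator of type $(3/4,1/4)$ with symbol in $L^2(\Ss^n)$. The order of that symbol is $p-n/8$, because $dv\simeq\delta_\xi^ndy$. The $L^2$-boundedness theorem for such operators gives
\begin{equation}\label{eq:L2}
T_a:H^{p-n/8}(\Mm)\to L^2(S\Mm).
\end{equation}

For fixed $(x,v)$, $T_a$ is a Fourier multiplier in normal coordinates, evaluated at $\zeta=0$. Let $A\in\Psi^{p'}$ have full symbol $A_x(\zeta,\xi)$ in these coordinates. The usual composition formula gives, modulo smoothing operators,
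\begin{equation}\label{eq:right}
T_aA=T_{a\#A_x},\qquad a\#A_x\sim\sum_\alpha\frac1{\alpha!}\,\p_\xi^\alpha a\cdot(-i\p_\zeta)^\alpha A_x(0,\xi).
\end{equation}
The term of index $\alpha$ lies in $\SSS^{p+p'-3|\alpha|/4}$. Vertical derivatives of $T_af$ act directly on $a$. If $H_e$ is the horizontal lift of $e\in T_x\Mm$, differentiating under the integral gives
\begin{equation}\label{eq:left}
H_eT_a=T_{\nabla_ea+a\#i\lr{Y_e,\xi}},\qquad Y_e(\zeta)=e-\tfrac13R(e,\zeta)\zeta+O(|\zeta|^3).
\end{equation}
Here $d\exp_x(\zeta)Y_e=J(1)$, where $J$ is the Jacobi field along $t\mapsto\exp_x(t\zeta)$ with $J(0)=e$ and $J'(0)=0$. The expansion follows from $J(1)=e-\frac12R(e,\zeta)\zeta+O(|\zeta|^3)$ and $d\exp_x(\zeta)=\Id-\frac16R(\cdot,\zeta)\zeta+O(|\zeta|^3)$.

\subsection{The effective Hamiltonian}

\begin{proposition}\label{prop:inter}
There are $a\in\psi+\SSS^{-1/2}$, with $\psi$ given by \eqref{eq:psi}, and an invertible accretive operator $\Theta\in D^{1/2}+\Psi^{-1}$, with the following properties. If
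\[
A=\Theta^2+c_1\Theta+c_2+c_3\Theta^{-1},
\]
then $P_\epsi T_a-T_aA$ is smoothing. The operator $W=\Theta^2$ equals $D+B$, where $B\in\Psi^{-1/2}$ has, modulo order $-3/4$, the symbol
\[
b(x,\xi)=-\frac{1-i}{8\sqrt{\epsi|\xi|}}\Ric(\omega,\omega).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We solve the flat problem. Let $s=1-\lr{v,\omega}$ and $\kappa=\frac{1-i}2\delta_\xi^{-2}$. The function $\exp(-\int_0^sq)$ is an eigenfunction of $\lr{v,\xi}-i\epsi\Delta_\Ss$ with eigenvalue $|\xi|-in\epsi q(0)$ when
\[
s(2-s)(q^2-q')-n(1-s)q+nq(0)=2\kappa^2s.
\]
Take $q=\kappa q_1+q_0+\kappa^{-1}q_{-1}$ and match the powers $\kappa^2,\kappa,1$. This determines functions that are smooth near $s=0$:
\[
q_1=\Big(1-\frac s2\Big)^{-1/2},\quad q_0=\frac{2-3n}{16}+\frac{8-11n}{128}s+O(s^2),\quad q_{-1}(0)=\frac{2n^2-9n+6}{256}.
\]
The remaining error is $O(s/\kappa)$, and $|\xi|-in\epsi q(0)=F(|\xi|)$. After cutting off, we obtain $a_0\in\psi+\SSS^{-1/2}$ with $\nabla a_0=0$ and
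\begin{equation}\label{eq:flat}
\big(\lr{v,\xi}-i\epsi\Delta_\Ss-F(|\xi|)\big)a_0\in\SSS^{-1}.
\end{equation}

\textbf{Step 2.} We compute the first error. In normal coordinates, the length of $\xi$ at $\zeta$ is
\[
|\xi|_\zeta=|\xi|\big(1+\tfrac16\lr{R_\omega\zeta,\zeta}+O(|\zeta|^3)\big),\qquad R_\omega=R(\cdot,\omega)\omega.
\]
The full symbol of $F(D)$ is $F(|\xi|_\zeta)$ plus a symbol of order $0$. The latter has order $-1$ at $\zeta=0$, where the first derivatives of the metric vanish. Combine \eqref{eq:right}, \eqref{eq:left} with $e=v$, and \eqref{eq:flat}. We find $P_\epsi T_{a_0}-T_{a_0}F(D)=T_{e_0}$, where only the terms with $|\alpha|=2$ survive modulo $\SSS^{-3/4}$:
\[
e_0=a_0\#\Big(-\big(\tfrac13+\tfrac16\big)|\xi|\lr{R_\omega\zeta,\zeta}\Big)=\frac1{2\sqrt{\epsi|\xi|}}\lr{R_\omega\p_y,\p_y}\psi\mod\SSS^{-3/4}.
\]

\textbf{Step 3.} We remove errors by induction. Let $Q_0=Q-\frac{(1+i)n}2$. The complex harmonic oscillator $Q_0$ is globally elliptic and equal to its transpose, and its kernel is $\C\psi$ \cite{Sj1}. Hence it has a continuous right inverse on the Schwartz functions $\phi$ with $\int\phi\psi=0$. Note that $\int\psi^2\ne0$.

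Suppose that $a\in\psi+\SSS^{-1/2}$, $A\in F(D)+\Psi^{-1/2}$ and $P_\epsi T_a-T_aA=T_e$ with $e\in\SSS^{-p}$, $p\ge1/2$. Choose a symbol $b'$ of order $-p$ and $a'\in\SSS^{-p-1/2}$ with
\[
b'=\frac{\int e\psi\,dy}{\int\psi^2dy},\qquad\sqrt{\epsi|\xi|}\,Q_0a'=e-b'\psi.
\]
Add $a'$ to $a$, and add an operator with symbol $b'$ to $A$. By \eqref{eq:rules}, \eqref{eq:right} and \eqref{eq:left}, the new error is in $\SSS^{-p-1/2}$. Asymptotic summation makes the error smoothing. Since
\[
\int\psi\,\lr{R_\omega\p_y,\p_y}\psi\,dy=-\frac{1-i}4\tr R_\omega\int\psi^2dy,
\]
the first correction to $F(D)$ has symbol $b$ modulo order $-3/4$.

\textbf{Step 4.} Adding $\Theta'\in\Psi^p$, $p\le-1$, to $\Theta$ changes $\Theta^2+c_1\Theta+c_2+c_3\Theta^{-1}$ by $2D^{1/2}\Theta'$ modulo $\Psi^p$. Starting from $D^{1/2}$, we can therefore make this expression equal to $A$ modulo a smoothing operator, with $\Theta^2-D=A-F(D)$ modulo $\Psi^{-1}$. Cutting off low frequencies makes $\|\Theta-D^{1/2}\|$ as small as we wish, so $\Theta$ is invertible and accretive. We redefine $A$ accordingly.
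\end{proof}

We now show that $W$ accounts for the whole first band. Set $T=\delta^{-n/2}(\int\psi)^{-1}T_a$.

\begin{lem}\label{lem:T}
The restriction of $T$ to $\WW$ is an $m_0$-lift.
\end{lem}

\begin{proof}
Let $a'\in\SSS^p$. By \eqref{eq:rules}, \eqref{eq:right} and \eqref{eq:left}, the operators $V_{ab}T_{a'}$, $H_jT_{a'}$ and $XT_{a'}-iT_{a'}D$ are combinations, with coefficients in $C^\infty(O\Mm)$, of operators with symbols of orders $p+\frac14$, $p+\frac34$ and $p+\frac12$. We have $\delta\simeq\mu^{-1/4}$ and $\mu\delta\simeq\mu^{3/4}$. Thus \eqref{eq:L2} gives $\|Tg\|_k\le C_k\|g\|$ for $g\in\WW$.

The part of order $3/4$ in the symbol of $H_jT_a+m_0V_jT_a(\epsi D)^{1/2}$ is $|\xi|\delta_\xi(m_0\p_{y_j}-iy_j)\psi=0$. Hence $\|\fa Tg\|_k=o(1)\|g\|$. Finally, integrating $a$ in $v$ gives
\begin{equation}\label{eq:ST}
ST=(\mu/D)^{n/4}(\Id+\Psi^{-1/2}),
\end{equation}
which is $\Id+o(1)$ on $\WW$.
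\end{proof}

Proposition~\ref{prop:grushin} thus applies for large $\mu$, with a fixed large $L$. Let $\Omega_\mu$ be the set of $z=\mu+O(\sqrt\mu)$ such that $\lambda=F(z)$ corresponds to some $w\in\Omega$ under \eqref{eq:PP}. It contains a disc $|z-\mu|\le c\sqrt\mu$. A characteristic value of a holomorphic Fredholm family is a point where it is not invertible. Its multiplicity is unchanged when the family is multiplied by invertible holomorphic families \cite{GoSi}.

\begin{proposition}\label{prop:eff}
For large $\mu$ there is a holomorphic family $\RR(z)$, $z\in\Omega_\mu$, of operators on $L^2(\Mm)$ with rank at most $\dim\WW$ and norm $O(\mu^{-\infty})$, with the following property. The points $z\in\Omega_\mu$ such that $F(z)\in\Sigma(P_\epsi)$ are the characteristic values of $W-z+\RR(z)$, with multiplicities.
\end{proposition}

\begin{proof}
Let $\chi=\theta(4(D-\mu)/\mu)$ and $A_\lambda=i\sigma^{-1/2}(A-\lambda)$. With semiclassical parameter $1/\mu$, the commutator $[A,\chi]$ is microlocalized where $(A-\lambda)/\mu$ is elliptic. The parametrix construction gives $[A,\chi]=K(\lambda)(A-\lambda)+O(\mu^{-\infty})$, with $K$ holomorphic and microlocalized in the same set. In particular $K\Pi=O(\mu^{-\infty})$. These remainders are bounded between any Sobolev spaces. Put $\widetilde T=T(\chi+K\Pi^\perp)$. Proposition~\ref{prop:inter} gives
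\[
(\PP-w)T\chi=\widetilde TA_\lambda+r,\qquad r=O(\mu^{-\infty}),\qquad\widetilde T\Pi=T\Pi.
\]
So for each $h\in H^1(\Mm)$, the pair $(T\chi h,0)$ solves \eqref{eq:grushin} with $f=(\widetilde TA_\lambda+r)h$ and $g=\Pi ST\chi h$. Therefore $E_-(\widetilde TA_\lambda+r)=-E_{-+}\Pi ST\chi$. Add $\Pi^\perp A_\lambda$ to both sides and use $E_-T\Pi=\Pi$:
\begin{equation}\label{eq:factor}
\big(\Id+E_-\widetilde T\Pi^\perp\big)\big(A_\lambda+E_-r\big)=\big(\Pi^\perp-E_{-+}\Pi\big)\big(\Pi^\perp A_\lambda+\Pi ST\chi\big).
\end{equation}

The first factor is unipotent. The last factor is invertible from $H^1$ to $L^2$. Indeed, decompose it along $\WW\oplus\WW^\perp$. By \eqref{eq:ST}, its first row is $(\Id+o(1),O(1))$. Since $A-F(D)$ is bounded, its second row is $(0,i\sigma^{-1/2}(F(D)-\lambda))+o(1)$, and $|F(t)-\lambda|\ge\ell/4$ when $t\in\operatorname{Spec}D$ and $|t-\mu|>\ell$. Thus the zeros of $\det E_{-+}$ are the characteristic values of $A_\lambda+E_-r$. By \eqref{eq:gbound}, $E_-r=O(\mu^{-\infty})$. Finally,
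\[
A-F(z)=G(z)(W-z),\qquad G(z)=\Id+\big(c_1-c_3z^{-1/2}\Theta^{-1}\big)\big(\Theta+z^{1/2}\big)^{-1}=\Id+O(\mu^{-1/2}).
\]
We take $\RR=-i\sqrt\sigma\,G^{-1}E_-r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

\textbf{Step 1.} Let $\lambda_j$ be a large eigenvalue in the first band and $\mu=\Re\lambda_j$. By Theorem~\ref{thm:1}, $z_j\in\Omega_\mu$. So there is a unit vector $f$ with $(D-z_j)f=-Bf+O(\mu^{-\infty})$. As $B$ is bounded, $\|(D-z_j)f\|\le C$. This implies $\|D^{-1/2}f\|\le C\mu^{-1/2}$, and then $\|(D-z_j)f\|\le C\mu^{-1/2}$. This is the first claim in $(i)$. The same holds for the eigenvalues $z_j'$ of $W$.

\textbf{Step 2.} We compare the $z_j$ with the $z_j'$. On the rectangle $|\Re z-\mu|<\mu^{1/3}$, $|\Im z|<4$, the operator $D-z-10i\Pi$ has a bounded inverse, and $B$ composed with this inverse is $O(\mu^{-1/2})$. The same is true of $D-z$ when $|\Im z|\ge1$. Define
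\[
f_1(z)=\det\Big(\Id+\big(\RR(z)+10i\Pi\big)\big(W-z-10i\Pi\big)^{-1}\Big),
\]
and define $f_0$ in the same way without $\RR$. These functions are holomorphic, and their zeros are the $z_j$ and the $z_j'$ respectively. Since $\dim\WW=O(\mu^d)$, we have $\log|f_k|\le C\mu^d$. For $|\Im z|\ge1$ we also have
\[
\log|f_k|\ge-C\mu^d,\qquad\log|f_1/f_0|=\log\big|\det\big(\Id+\RR(W-z)^{-1}\big)\big|=O(\mu^{-\infty}).
\]
Apply Jensen's formula and the mean value inequality on discs centered on $\Im z=1$. On unit squares in $|\Im z|\le1$ away from the ends of the rectangle, the number of zeros of $f_k$ and the $L^1$-norm of $\log|f_k|$ are $O(\mu^d)$. In particular $\sum e^{-itz_j}$ is a distribution.

Let $h(z)=\hat\varphi(z-\mu)\,\theta(\Im z)\,\theta(\mu^{-1/4}\Re(z-\mu))$. Its Laplacian $\nabla^2h$ is bounded, and it is $O(\mu^{-\infty})$ for $|\Im z|\le1$. Hence
\[
\sum_jh(z_j)-\sum_jh(z_j')=\frac1{2\pi}\int_\C\nabla^2h\,\log|f_1/f_0|=O(\mu^{-\infty}).
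\]
The cutoffs can be removed because $\hat\varphi$ decays rapidly in strips. Lidskii's theorem, applied to the smoothing operator $\int\varphi(t)e^{it(\mu-W)}dt$, now gives
\begin{equation}\label{eq:compare}
\sum_j\hat\varphi(z_j-\mu)=\Tr\int\varphi(t)e^{it(\mu-W)}dt+O(|\mu|^{-\infty}).
\end{equation}
For $\mu\to-\infty$ both sides are negligible. Since $\varphi$ is arbitrary and $D-\sqrt\Delta$ is smoothing, this is the first claim in $(ii)$.

\textbf{Step 3.} Write $e^{-itW}=e^{-itD}C(t)$ and $B(s)=e^{isD}Be^{-isD}$. By Egorov's theorem and the Dyson series, $C(t)$ is a smooth family in $\Psi^0$, and
\[
C(t)=\Id-i\int_0^tB(s)\,ds+\Psi^{-1}=\Id-itB+t^2\Psi^{-1/2}.
\]
Now (W1) completes $(ii)$. The first expression and (W3) give $(iv)$, since
\[
-i\mu^{-1/2}\int_\gamma b=\frac{1+i}{8\sqrt{\epsi\mu}}\int_\gamma\Ric(\dot\gamma,\dot\gamma).
\]
A factor $it$ under the integral differentiates in $\mu$. So the second expression and (W2) show that, for $\varphi$ as in $(iii)$, the trace in \eqref{eq:compare} equals
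\[
2\pi c_\Mm\Big(\mu^{d-1}-\p_\mu\big(\mu^{d-3/2}\big)\int_{S\Mm}b\,d\nu\Big)+O(\mu^{d-11/4}).
\]
This is $(iii)$.

\textbf{Step 4.} Choose $\varphi$ with small support, $\hat\varphi\ge0$ on $\R$ and $\hat\varphi>0$ on $[-1,1]$. The sum \eqref{eq:compare} is $O(\mu^{d-1})$. Suppose that unit intervals near $\mu$ contain $O(\mu^p)$ of the $\Re z_j$. By Step 1, replacing $z_j$ by $\Re z_j$ changes the sum by $O(\mu^{p-1/2})$, so $p$ can be lowered to $\max(d-1,p-1/2)$. Starting from $p=d$, we reach $p=d-1$.

Now take $\varphi$ as in $(iii)$. We have $\int_\R\hat\varphi(z-\mu)d\mu=2\pi$ for every $z\in\C$. Hence
\[
\int_{-\infty}^r\sum_j\hat\varphi(z_j-\mu)\,d\mu=2\pi\,\#\{j:\Re z_j\le r\}+O(r^{d-1}),
\]
and $(iii)$ gives the Weyl law in $(i)$.\qed

\section{The small noise limit}\label{sec:6}

\subsection{The Jacobi equation at complex energy}
The next lemma is a geometric form of known facts on ergodic Schr\"odinger operators \cite{CS,KS}.

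\begin{lem}\label{lem:ric}
$(a)$ The function $\sigma\mapsto\Lambda(2i\sigma)$ is real analytic on $(0,\infty)$ and tends to $h_\nu$ at $0$.

$(b)$ For large $\sigma$, the equation $r_m=0$ in \eqref{eq:ladderm} has a continuous, symmetric, equivariant solution $m_\sigma=m_0+O(\sigma^{-1})$, which is $C^1$ along the flow. Moreover
\begin{equation}\label{eq:Lambda}
\Lambda(2i\sigma)=\sqrt\sigma\,\Re\int\tr m_\sigma\,d\nu=n\sqrt\sigma-\frac{\int\tr R\,d\nu}{4\sqrt\sigma}+\frac{\int\tr R^2\,d\nu+o(1)}{32\,\sigma^{3/2}}\quad(\sigma\to\infty).
\end{equation}
\end{lem}

\begin{proof}
Let $\Im E>0$. Along solutions of \eqref{eq:jacobi}, the form $\mathsf q=-\Im\lr{J',J}$ has derivative $\Im E\,|J|^2$. By compactness, $\mathsf q(1)-\mathsf q(0)\ge c(|J(0)|^2+|J'(0)|^2)$. The $n$-dimensional subspaces on which $\mathsf q>0$ are graphs $J'=\mathsf UJ$, and they form a domain biholomorphic to a matrix ball. The time-one maps send this domain into a fixed compact subset. So they contract its Carath\'eodory metric, locally uniformly in $E$. This gives an invariant continuous field $\mathsf U_E$, holomorphic in $E$.

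On its graph $\mathsf q$ grows exponentially. Since the cocycle is complex symplectic, this graph carries the $n$ largest exponents. Hence $\Lambda(E)=\Re\int\tr\mathsf U_E\,d\nu$ is harmonic for $\Im E>0$, and also for $\Im E<0$ by conjugation.

If $\Phi_t$ denotes the cocycle, $\Lambda$ is the decreasing limit of $2^{-k}\int\log\|\wedge^n\Phi_{2^k}\|\,d\nu$. It is thus subharmonic on $\C$, with Riesz measure $\varrho$ carried by $\R$. Near $0$ it equals $\int_{-1}^1\log|E-t|\,d\varrho(t)$ plus a harmonic function. Monotone convergence gives $\Lambda(2i\sigma)\to\Lambda(0)=h_\nu$.

For $(b)$, write $m=m_0+q$. The equation $\sigma^{-1/2}Xq+2m_0q+q^2+\sigma^{-1}R=0$ follows from
\[
q=-\int_0^\infty e^{-2m_0t}\,(q^2+\sigma^{-1}R)\circ e^{-tX/\sqrt\sigma}\,dt.
\]
For large $\sigma$ this is a contraction on a ball of radius $O(\sigma^{-1})$ in the continuous symmetric equivariant fields. Its fixed point satisfies $q=-R/(2m_0\sigma)+o(\sigma^{-1})$. The graph $J'=\sqrt\sigma\,m_\sigma J$ is invariant for $E=2i\sigma$ and expanding, which gives the first equality in \eqref{eq:Lambda}. The second follows from $\int\tr(2m_0q+q^2+\sigma^{-1}R)\,d\nu=0$.
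\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}
The last assertion is Lemma~\ref{lem:ric}$(a)$. Fix $\sigma\ge\sigma_0$ with $\sigma_0$ large, and let $\mu=\sigma/\epsi$. Put
\[
b_\sigma=-\frac i2\sqrt\sigma\tr m_\sigma,\qquad b_*=\int b_\sigma\,d\nu,\qquad N=c_\Mm\mu^{d-1}.
\]
By \eqref{eq:Lambda}, $\Im b_*=-\Lambda(2i\sigma)/2$. Below, $\epsi$ is small depending on $L$, and constants do not depend on $L$.

\textbf{Step 1.} We compute $E_{-+}$. Mollify $m_\sigma$ and average over $O(n)$. By Friedrichs' lemma we obtain a smooth symmetric tensor $m$ with $|m-m_\sigma|+|r_m|\le L^{-2}$. Use the $m$-lift of Lemma~\ref{lem:static}$(c)$, and solve \eqref{eq:grushin} with $f=0$ and $\|g\|=1$. By \eqref{eq:gbound}, $\|u\|_k+\|u_-\|=O(L)$. Then \eqref{eq:ladderm}, \eqref{eq:mult} and \eqref{eq:lift} give
\[
\|(\PP-w+m)\fa_mu\|_k=O(L^{-1}).
\]
Apply Proposition~\ref{prop:res} at $w-m_0$, for one fixed large $k$, and absorb $m-m_0$. We get $\|\fa_mu\|_k=O(L^{-1})$. Also $\|\XX u\|_k=O(L^2\delta)$. Lemma~\ref{lem:moment} now yields, uniformly in $w\in\Omega$ and $g$,
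\[
\Big(\Delta_\mu+iw-\frac i2\Op(\tr m)\Big)Su=iu_-+O(L^{-1}).
\]
Since $Su\to0$ weakly, only the essential norm of $\Op(\tr m)$ matters here. Applying $\Pi^\perp$ gives $\|\Pi^\perp Su\|=O(L^{-1})$. Applying $\Pi$ then computes $u_-=E_{-+}g$. In the variable $z=\lambda-\mu-b_*$, the result is
\begin{equation}\label{eq:E}
E(z):=i\sqrt\sigma\,E_{-+}=D_0-z+B_0+\RR(z)\quad\text{on }\WW,\qquad\|\RR(z)\|=O(\ell^{-1}).
\end{equation}
Here $D_0=D-\mu$ and $B_0=\Pi\Op(-\frac i2\sqrt\sigma\tr m-b_*)\Pi$.

For $\sigma_0$ large we have $\|B_0\|\le1/4$, and $E$ is holomorphic on $|\Re z|<\ell/3$, $|\Im z|<4$. By Theorem~\ref{thm:1}, the eigenvalues of the first band with $|\Re z|<\ell/3$ correspond to points of $\Omega$. They are therefore the zeros $z_j$ of $\det E$, and these satisfy $|\Im z_j|<1/2$.

\textbf{Step 2.} From now on, $o(1)$ refers to $\epsi\to0$ followed by $\ell\to\infty$. By \eqref{eq:weyl}, $D_0$ has $O(N)$ eigenvalues in each unit interval. For $c\in C^\infty(S\Mm)$ and $k\in C([-1,1])$, approximation of $k$ by step functions gives
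\begin{equation}\label{eq:szego}
\frac{\Tr\big(\Pi\Op(c)\Pi\,k(D_0/\ell)\big)}{\ell N}=\int c\,d\nu\int_{-1}^1k+o(1),\qquad\frac{\|\Op(c)\Pi\|_\HS^2}{\ell N}=2\int|c|^2d\nu+o(1).
\end{equation}
These formulas persist if $c$ depends on $\ell$ and converges uniformly, because $\limsup_{\epsi\to0}\|\Op(c)\Pi\|\le\sup|c|$.

Fix $0\le\phi\in C_0^\infty((-\frac13,\frac13))$ with $\int\phi=1$. Write $z=x+iy$, and define
\[
[h]=\frac1{\ell N}\int\phi\Big(\frac x\ell\Big)h(x)\,dx,\qquad\rho=\frac1{\ell N}\sum_j\phi\Big(\frac{\Re z_j}\ell\Big)\boldsymbol\delta_{\Im z_j},
\]
where $\boldsymbol\delta$ is a Dirac mass. Let
\[
\Phi(y)=\big[\log|\det E(z)|\big],\qquad\Phi_0(y)=\big[\log|\det(D_0-z)|\big].
\]
We have $\log|\det E|\le C\ell N\log\ell$, and $\log|\det E|\ge-C\ell N$ for $|y|\ge1$. By subharmonicity, its $L^1$-norm on unit squares is $O(\ell N\log\ell)$. Its Laplacian is $2\pi$ times the counting measure of the $z_j$. Two integrations by parts in $x$ give
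\begin{equation}\label{eq:Phi}
\Phi''=2\pi\rho+O(\ell^{-1}\log\ell)_{L^1}\quad\text{on }(-3,3).
\end{equation}
Differentiating $\Phi_0$ produces the Poisson kernel. By \eqref{eq:szego} with $c=1$,
\begin{equation}\label{eq:Phi0}
\Phi_0(y)=\Phi_0(0)+\pi|y|+o(1),\qquad|y|\le3.
\end{equation}

\textbf{Step 3.} We claim that $\Phi=\Phi_0+o(1)$ for $1\le|y|\le3$. The trace norm of $(D_0-z)^{-1}$ is $O(N\log\ell)$. So removing $\RR$ from \eqref{eq:E} changes $\Phi$ by $O(\ell^{-1}\log\ell)$. What remains of $\Phi-\Phi_0$ is
\[
\frac1{\ell N}\Re\int_0^1\Tr(B_0K_s)\,ds,\qquad K_s=\int\phi\Big(\frac x\ell\Big)(D_0+sB_0-z)^{-1}dx.
\]
For $y\ge1$, write the resolvent as a Laplace transform and use Duhamel's formula:
\begin{equation}\label{eq:K}
K_s=i\int_0^\infty\hat\phi(-t)\,e^{-ty/\ell}e^{-it(D_0+sB_0)/\ell}\,dt=k(D_0/\ell)+O(\ell^{-1}),
\end{equation}
with $k$ continuous and independent of $\ell$. The case $y\le-1$ is symmetric. The symbol of $B_0$ converges to $b_\sigma-b_*$, which has mean zero. So \eqref{eq:szego} proves the claim.

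Test \eqref{eq:Phi} against $\theta(y)$, $y\theta(y)$ and $|y|\theta(y)$, and use \eqref{eq:Phi0}. We obtain
\begin{equation}\label{eq:moments}
\int d\rho=1+o(1),\qquad\int y\,d\rho=o(1),\qquad\pi\int|y|\,d\rho=\Phi(0)-\Phi_0(0)+o(1).
\end{equation}
Take $\ell=4r$ and approximate $1_{[-1/4,1/4]}$ from above and below by multiples of such functions $\phi$. The first two formulas in \eqref{eq:moments} give the count and the mean in Theorem~\ref{thm:3}.

\textbf{Step 4.} Assume that the flow is ergodic. It remains to prove $\Phi(0)\le\Phi_0(0)+o(1)$. Given $0<\tau<1$, the mean ergodic theorem provides $\beta\in C^\infty(S\Mm)$ with $\|b_\sigma-b_*+iX\beta\|_{L^2(\nu)}\le\tau$. Let $G=\Pi\Op(\beta)\Pi$, so that $[G,D_0]=\Pi\Op(iX\beta)\Pi+o(1)$.

Since $[D,\Op(\beta)]$ is bounded, $\Pi^\perp\Op(\beta)$ is $O((1+s)^{-1})$ on a unit eigenvector of $D_0$ whose eigenvalue is at distance $s$ from $\pm\ell$. Hence $\|\Pi^\perp\Op(\beta)\Pi\|_\HS^2=O(N)$, and similarly for the adjoint. Operators in $\Psi^0$ commute modulo compact operators. Therefore the commutators of $G$ with $B_0$ and with $[G,D_0]$ have squared Hilbert--Schmidt norm $o(\ell N)$. With \eqref{eq:szego}, we get
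\[
e^GE(x)e^{-G}=D_0-x+B_1+\RR_1(x),\qquad\|B_1\|_\HS^2\le(2\tau^2+o(1))\ell N,\qquad\RR_1=O_\tau(\ell^{-1}).
\]
Write the right hand side as $(\Id+Y)(D_0-x-i\tau)$, where
\[
Y=(B_1+i\tau+\RR_1)(D_0-x-i\tau)^{-1}.
\]
We use the inequality $\log|\det(\Id+Y)|\le\Re\Tr Y+\frac12\|Y\|_\HS^2$. After averaging in $x$, the term $\RR_1$ contributes $o(1)$, as in Step 3. The first equality in \eqref{eq:K}, with $s=0$ and $y=\tau$, shows that $K_0$ is bounded uniformly in $\tau$. Also $\int|t-x-i\tau|^{-2}dx=\pi/\tau$ for real $t$. Hence
\[
\big|[\Tr Y]\big|\le\frac{C\|B_1+i\tau\|_\HS}{\sqrt{\ell N}}+o(1),\qquad\big[\|Y\|_\HS^2\big]\le\frac{C\|B_1+i\tau\|_\HS^2}{\tau\ell N}+o(1).
\]
Both are at most $C\tau+o(1)$. Thus $\Phi(0)\le\Phi_0(\tau)+C\tau+o(1)$. We conclude with \eqref{eq:Phi0}, since $\tau$ is arbitrary.\qed

\subsection{Proof of Corollary \ref{cor}}
By Theorems~\ref{thm:1} and~\ref{thm:2}$(i)$, the smallest limit point of $-\Im\lambda/\sqrt{\Re\lambda}$, as $\Re\lambda\to+\infty$ in $\Sigma(P_\epsi)$, is $n\sqrt\epsi/2$, and it is isolated. This identifies the first band up to a finite set. Its counting function gives $d$ and $\vol(\Mm)$. We then know $\epsi$, $F$ and the $z_j$.

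Theorem~\ref{thm:2}$(iii)$ gives $\int\Ric(v,v)\,d\nu$, which is the mean scalar curvature divided by $d$. For $d=2$, the Gauss--Bonnet formula gives the Euler characteristic. Under the hypothesis on closed geodesics, each length receives in Theorem~\ref{thm:2}$(iv)$ only the two equal contributions of a geodesic and of its reverse. So there is no cancellation, and the two terms of the expansion give the remaining quantities in $(i)$.

For $(ii)$, Theorem~\ref{thm:3} gives $\Lambda(2i\sigma)$ for all large $\sigma$. Analytic continuation gives it for all $\sigma>0$, and its limit at $0$ is $h_\nu$. By \eqref{eq:Lambda} we also know $k=n^{-1}\int\tr R\,d\nu$ and
\[
\int\tr(R-k)^2\,d\nu=\int\tr R^2\,d\nu-nk^2.
\]
This integral vanishes exactly when $\Mm$ has constant curvature $k$. Among manifolds of constant curvature $k>0$ and dimension $d$, the sphere is determined by its volume.\qed

\end{document}
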